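\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{example}{Example}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ent}{ent}
\newcommand{\DF}{\mathcal{E}}

\begin{document}

\title[Oscillation of heat and resolvent kernels]{Anomalous diffusions have no local Weyl law: oscillation of the heat and resolvent kernels on fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A basic fact about the Laplacian on a post-critically finite self-similar (pcfss) set is that its kernels obey power laws on the diagonal. If $d_s$ is the spectral dimension, then the heat kernel $p_t(x,x)$ is comparable to $t^{-d_s/2}$ for small $t$ \cite{HK,Kig}. Rogers \cite{Rog} showed from the self-similar structure that the Neumann resolvent kernel $G^{(\lambda)}(x,x)$ is comparable to $\lambda^{d_s/2-1}$ for large $\lambda$, and used resolvent estimates to bound other functions of the Laplacian. On a Riemannian manifold the corresponding powers are the leading terms of asymptotic expansions. These expansions give the local Weyl law and the meromorphic continuation of the kernels of complex powers \cite{MP}. The question of whether anything similar is true on fractals goes back to Barlow and Perkins \cite{BP}. It has a good answer after integration in $x$, for Kigami and Lapidus \cite{KL} proved that the normalized eigenvalue counting function of a pcfss set is asymptotically constant or log-periodic.

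Our aim is to show that at individual points the answer is negative in a strong sense, and that anomalous diffusion alone is the cause. We assume standard heat kernel bounds and a condition on chains which, in a geodesic space, says that the walk dimension exceeds $2$. No self-similarity or symmetry is needed. We prove that $p_t(x,x)$ varies by a definite factor on every ball of the diffusive size (Theorem~\ref{spacethm}). We deduce that, at almost every point, its oscillation as a function of $\log t$ has \emph{positive entropy}, and that this remains true after convolution with any non-zero integrable function (Theorem~\ref{mainthm}). In particular $p_t(x,x)$ is neither regularly varying, nor asymptotically log-periodic, nor asymptotically almost periodic. The result covers all generalized Sierpinski carpets and, with the natural measure, every pcfss set with regular harmonic structure except the interval.

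The closest earlier work is that of Kajino, which followed the discovery by Grabner and Woess \cite{GW} of periodic oscillation on the Sierpinski graph. In \cite{Kaj1} he proved that $t^{d_s/2}p_t(x,x)$ has no limit at generic points of a class of pcfss sets that includes affine nested fractals, and at every point of certain gaskets. In \cite{Kaj2} he excluded both regular variation and log-periodicity at generic points of the generalized Sierpinski carpets and of most of the usual nested fractals, and excluded regular variation on pcfss sets having an additional topological property. Those arguments use self-similarity together with special features of the set, and they left open the question of log-periodicity on the Sierpinski gasket itself. We remove these restrictions. In one respect our conclusions are weaker, since they hold at almost every point rather than at every point. For periodicity this cannot be avoided, because periodic behavior does occur at fixed points of the defining maps \cite{Kaj1}. Our method also says nothing about the trace of the heat kernel, or about Gaussian spaces of non-integer dimension.

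The stability under convolution lets us treat other kernels. On an Ahlfors regular space the same conclusion holds for the diagonal of $\varphi(-t\Delta)$, for every non-zero $\varphi$ of sufficient decay (Theorem~\ref{multiplierthm}). This includes the spectral function and, when $d_s<2$, the resolvent on every ray off the spectrum. We also find that the diagonal of $(-\Delta)^{-s}$ has the line $\re s=d_s/2$ as a \emph{natural boundary} at almost every point (Theorem~\ref{zetathm}). As far as we know, neither this nor the positivity of entropy was previously known for any of the standard fractals.

The paper is organized as follows. Section~\ref{prelim} gives the setting and the definition of entropy. Section~\ref{chains} introduces the chain condition and verifies it on pcfss sets. The main idea is in Section~\ref{space}: if the diagonal were nearly constant on a ball, then the map $y\mapsto p_{t/2}(y,\cdot)$ into $L^2$ would move too slowly along a short chain to separate its endpoints. In Section~\ref{frequency} a uniqueness theorem from complex analysis shows that the resulting oscillation is present at every frequency. Section~\ref{time} converts oscillation in space into oscillation in time, and Section~\ref{other} deals with other kernels and with examples.

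\section{Acknowledgements}

Several ideas are borrowed. The embedding by heat kernels is due to B\'erard, Besson and Gallot \cite{BBG}. Its use here is modelled on the work of Lee and Peres \cite{LP}, in which Hilbert space valued maps give diffusive lower bounds on transitive graphs. A chaining argument like ours was used by Kajino and Murugan \cite{KM} to prove singularity of energy measures, and Lemma~\ref{hellinger} is a quantitative form of such singularity in the manner of Hino \cite{Hin}. Obtaining a natural boundary from two limits that agree in the past follows Breuer and Simon \cite{BS}. The covering argument in Proposition~\ref{porous} is the usual one for porous sets.

\section{Heat Kernels: Volume, Decay, Continuity, Spectral Measures and Entropy}\label{prelim}

Let $(X,d)$ be a separable metric space with a Borel measure $\mu$. We suppose that $V(x,r)=\mu(B(x,r))$ is positive and finite and that $V(x,2r)\leq CV(x,r)$ for all $x$ and $r$. Then there is $D>0$ such that
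\begin{equation}\label{doubling}
V(x,R)\leq C\Bigl(\frac{R+d(x,y)}{r}\Bigr)^{D}V(y,r),\qquad 0<r\leq R.
\end{equation}
Let $\Delta$ be a non-positive self-adjoint operator on $L^2(\mu)$ such that $e^{t\Delta}$ has a continuous, symmetric kernel $p_t(x,y)\geq0$, with
\[
\int p_t(x,z)\,d\mu(z)=1,\qquad \int p_s(x,z)p_t(z,y)\,d\mu(z)=p_{s+t}(x,y)
\]
for all $x,y\in X$. The following is in force throughout.

\begin{assumption}\label{heatassumption}
There are positive constants $\beta,\kappa,\theta,c,C$ such that for $0<t\leq1$ and $x,y,z\in X$
\begin{align}
p_t(x,y)&\leq \frac{C}{V(x,t^{1/\beta})}\exp\Bigl(-c\bigl(t^{-1/\beta}d(x,y)\bigr)^{\kappa}\Bigr),\label{upper}\\
|p_t(x,z)-p_t(y,z)|&\leq \frac{C}{V(x,t^{1/\beta})}\bigl(t^{-1/\beta}d(x,y)\bigr)^{\theta}\quad\text{if } d(x,y)\leq t^{1/\beta}.\label{holder}
\end{align}
\end{assumption}

These are the familiar consequences of a parabolic Harnack inequality with walk dimension $\beta$, see \cite{BGK}. We call $\mu$ \emph{$\alpha$-regular} if $V(x,r)$ is comparable to $r^\alpha$ for $r\leq1$. In that case $X$ has Hausdorff dimension $\alpha$, and we put $a=\alpha/\beta=d_s/2$.

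\begin{notation}
The relation $A\lesssim B$ means $A\leq CB$ for a constant that depends only on the standing assumptions, and $A\simeq B$ means that this holds in both directions.
\end{notation}

Since $p_{t+2\varepsilon}(x,x)=\langle e^{t\Delta}p_\varepsilon(x,\cdot),p_\varepsilon(x,\cdot)\rangle$, the spectral theorem gives a unique measure $\nu_x$ on $[0,\infty)$ with
\[
p_t(x,x)=\int e^{-t\lambda}\,d\nu_x(\lambda),\qquad t>0.
\]
The diagonal of a function $\varphi(-\Delta)$ means $\int\varphi\,d\nu_x$. If $-\Delta$ has an orthonormal basis of eigenfunctions $\phi_j$ with eigenvalues $\lambda_j$, then $\nu_x=\sum_j\phi_j(x)^2\delta_{\lambda_j}$.

\begin{lemma}\label{basic}
There is $\varepsilon_0\in(0,1)$ such that the following hold for $0<t\leq1$.
\begin{enumerate}
\item $\int p_t(x,y)d(x,y)^m\,d\mu(y)\leq C_m t^{m/\beta}$ for every $m>0$.
\item $p_t(x,y)\simeq V(x,t^{1/\beta})^{-1}$ if $d(x,y)\leq\varepsilon_0t^{1/\beta}$.
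\item $0\leq -t\,\partial_tp_t(x,x)\leq p_{t/2}(x,x)\lesssim p_t(x,x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), sum \eqref{upper} over dyadic annuli using \eqref{doubling}. It follows that for some $M$ the function $p_{t/2}(x,\cdot)$ has at least half its mass in $B(x,Mt^{1/\beta})$. By the Cauchy--Schwarz inequality,
\[
p_t(x,x)=\|p_{t/2}(x,\cdot)\|_2^2\geq \tfrac14V(x,Mt^{1/\beta})^{-1}.
\]
Together with \eqref{upper} and \eqref{holder} this gives (2). For (3), integrate $t\lambda e^{-t\lambda}\leq e^{-t\lambda/2}$ against $\nu_x$ and use (2).
\end{proof}

We measure the complexity of a function by the entropy of its translates at $+\infty$.

\begin{definition}
Let $g:\mathbb{R}\to\mathbb{C}$ be bounded. Let $N(g,\varepsilon,T)$ be the least size of a family of functions on $[0,T]$ such that, for all sufficiently large $u$, the translate $g(u+\cdot)$ is uniformly within $\varepsilon$ of a member of the family. Set
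\[
\ent(g)=\sup_{\varepsilon>0}\ \limsup_{T\to\infty}\frac1T\log N(g,\varepsilon,T).
\]
\end{definition}

The entropy is unchanged by adding a function that tends to $0$ at $+\infty$. If $g$ is almost periodic in the sense of Bohr, then its translates are totally bounded in the uniform norm, so $\ent(g)=0$. This includes constants and continuous periodic functions.

\begin{lemma}\label{convolution}
If $g$ is bounded and measurable, $\ent(g)=0$ and $\psi\in L^1(\mathbb{R})$, then $\ent(\psi*g)=0$.
\end{lemma}
\begin{proof}
Choose $M$ with $\int_{|w|>M}|\psi|\leq\varepsilon$. Suppose two translates of $g$ differ by at most $2\varepsilon$ on $[-M,T+M]$. Then the corresponding translates of $\psi*g$ differ by at most $\varepsilon'=2\varepsilon(\|\psi\|_1+\|g\|_\infty)$ on $[0,T]$. Hence $N(\psi*g,\varepsilon',T)\leq N(g,\varepsilon,T+2M)$.
\end{proof}

\section{Short Chemical Paths}\label{chains}

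A diffusion takes time about $\delta^\beta r^\beta$ to make a step of size $\delta r$. It would therefore take time about $n^2\delta^\beta r^\beta$ to cross a chain of $n$ such steps if it could not leave the chain. We call the diffusion anomalous if every ball contains chains for which this is much less than $r^\beta$.

\begin{assumption}\label{chainassumption}
There are $c_*,r_*>0$ with the following property. For each $\eta>0$ there is $\delta>0$ such that every ball $B(x,r)$ with $r\leq r_*$ contains points $x_0,\dotsc,x_n$ satisfying
\[
d(x_0,x_n)\geq c_*r,\qquad d(x_{i-1},x_i)\leq\delta r\quad(1\leq i\leq n),\qquad n^2\delta^\beta\leq\eta.
\]
\end{assumption}

In a geodesic space with more than one point we may take $n\simeq\delta^{-1}$, so the assumption holds exactly when $\beta>2$. The resistance metric on a pcfss set is usually not geodesic, and in the rest of this section we show that the assumption nevertheless holds.

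Let $X$ be a connected pcfss set with maps $F_j$ and boundary $V_0$. Fix a regular harmonic structure with Dirichlet form $\DF$, scalings $0<r_j<1$ and resistance metric $R$, as in \cite{Kig,Rog}. Define $S$ by $\sum_jr_j^S=1$, let $\mu$ be the self-similar measure with weights $\mu_j=r_j^S$, and let $\Delta$ be the Neumann Laplacian.

\begin{theorem}\label{pcfthm}
In the metric $R$ the measure $\mu$ is $S$-regular, and Assumption~\ref{heatassumption} holds with $\beta=S+1$. Either Assumption~\ref{chainassumption} also holds, or $X$ is an interval on which $\DF$ and $\mu$ are constant multiples of the usual energy and Lebesgue measure.
\end{theorem}

We use the usual notation $F_w$, $r_w$, $\mu_w$ for a word $w$, and put $\DF_w(f)=r_w^{-1}\DF(f\circ F_w)$. Let $\Theta_k$ be the partition consisting of the words $w$ with $r_w\leq e^{-k}$ that have no shorter initial segment with this property. Then $r_w\simeq e^{-k}$ on $\Theta_k$, and $\DF=\sum_{w\in\Theta_k}\DF_w$. Let $d_k$ be the chemical distance, meaning the distance in the graph that joins all pairs of points of $F_w(V_0)$ for each $w\in\Theta_k$.

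The following facts are known, see \cite[Section~8]{Bar} and \cite{HK,Kig}. We have $R(F_wx,F_wy)\leq r_wR(x,y)$, and for $w\in\Theta_k$ distinct points of $F_w(V_0)$ are at distance $\simeq e^{-k}$. The measure $\mu$ is $S$-regular, and the heat kernel is continuous, has total mass $1$ and satisfies \eqref{upper} with $\beta=S+1$. The estimate \eqref{holder} follows with $\theta=1/2$, because
\[
|p_t(x,z)-p_t(y,z)|^2\leq R(x,y)\,\DF\bigl(p_t(\cdot,z)\bigr)\leq R(x,y)\,t^{-1}p_t(z,z).
\]
It remains to prove the dichotomy, for which we need two lemmas.

\begin{lemma}\label{interval}
We have $S\geq1$. If $S=1$, then $X$ is an interval as in Theorem~\ref{pcfthm}.
\end{lemma}
\begin{proof}
Let $p,q\in V_0$ attain the maximum $R_0$ of $R$ on $V_0\times V_0$. By connectedness there are points $p=z_0,\dotsc,z_m=q$ and distinct indices $j_1,\dotsc,j_m$ with $z_{i-1},z_i\in F_{j_i}(V_0)$. Then
\[
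R_0\leq\sum_iR(z_{i-1},z_i)\leq R_0\sum_ir_{j_i}\leq R_0\sum_jr_j,
\]
so $S\geq1$.

If $S=1$ these are equalities. Every cell then occurs in the chain, and each pair $z_{i-1},z_i$ is the image of another maximizing pair. Iterating, we obtain nested chains from $p$ to $q$. The $n$th has one step of length $r_wR_0$ in each cell $F_w(X)$ with $|w|=n$, and its total length is $R_0=R(p,q)$. The map $x\mapsto R(p,x)$ is therefore isometric on the union of these chains, which is dense, and so is an isometry of $X$ onto $[0,R_0]$. Since $\mu_w=r_w$, it carries $\mu$ to normalized length. Finally, a resistance form is determined by its metric \cite[Section~2.3]{Kig}.
\end{proof}

\begin{lemma}\label{hellinger}
If $S>1$, there is $\varepsilon>0$ such that every harmonic function $h$ satisfies
\[
\sum_{w\in\Theta_k}\bigl(\DF_w(h)\mu_w\bigr)^{1/2}\lesssim e^{-\varepsilon k}\DF(h)^{1/2}.
\]
\end{lemma}
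\begin{proof}
By the Cauchy--Schwarz inequality, sums of this type do not increase when the partition is refined. Let $H_n(h)$ be the sum over all words of length $n$. Let $\gamma_n\leq1$ be its maximum over the harmonic functions with $\DF(h)=1$, which form a compact set modulo constants. Since $h\circ F_w$ is harmonic, $\gamma_{n+m}\leq\gamma_n\gamma_m$. All words in $\Theta_k$ have length $\gtrsim k$, so it suffices to find one $n$ with $\gamma_n<1$.

Suppose there is none. The sets $\{h:\DF(h)=H_n(h)=1\}$ are then non-empty, compact and nested, so they have a common element $h$. Equality in the Cauchy--Schwarz inequality gives $\DF_w(h)=\mu_w$ for all $w$.

For $p\in V_0$ let $f_n$ be harmonic on the cells of level $n$, equal to $1$ at $p$, and equal to $0$ at the other boundary points of these cells. As $h$ is harmonic,
\[
|\DF(h,f_0)|=|\DF(h,f_n)|\lesssim\sum_{|w|=n,\ p\in F_w(V_0)}\mu_w^{1/2}r_w^{-1/2}.
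\]
The number of terms is bounded because $p$ has finitely many addresses, and each term equals $r_w^{(S-1)/2}$, which tends to $0$. Thus $\DF(h,f_0)=0$ for every $p$. These functions $f_0$ span the harmonic functions, so $\DF(h)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pcfthm}]
By Lemma~\ref{interval} we may suppose $S>1$. Fix distinct $p,q\in V_0$, and let $h$ satisfy $\DF(h,f)=f(p)-f(q)$ for all $f\in\dom(\DF)$. This function is harmonic. Let $f$ be harmonic on the cells of $\Theta_m$ and equal to $d_m(q,\cdot)$ on their boundary points. Then $\DF_w(f)\lesssim r_w^{-1}=r_w^{-\beta}\mu_w$ for $w\in\Theta_m$, and Lemma~\ref{hellinger} gives
\[
d_m(p,q)=\DF(h,f)\lesssim e^{m\beta/2}\sum_{w\in\Theta_m}\bigl(\DF_w(h)\mu_w\bigr)^{1/2}\lesssim e^{m(\beta/2-\varepsilon)}.
\]
Every ball $B(x,r)$ with $r\leq1$ contains a cell $F_w(X)$ with $w\in\Theta_k$ and $e^{-k}\simeq r$. The image under $F_w$ of a $d_m$ geodesic from $p$ to $q$ is a chain in this ball whose endpoints are at distance $\gtrsim r$. Its steps have size at most $\delta r$, where $\delta=Ce^{-m}$. Its length $n$ satisfies $n^2\delta^\beta\lesssim e^{-2\varepsilon m}$, which is less than $\eta$ for large $m$.
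\end{proof}

From now on $X$ is any space satisfying Assumptions~\ref{heatassumption} and~\ref{chainassumption}.

\section{Oscillation of the heat kernel in space}\label{space}

\begin{theorem}\label{spacethm}
There are $K\geq1$ and $c_0,t_0\in(0,1)$ such that for every $x\in X$ and $t\leq t_0$ there is $y\in B(x,Kt^{1/\beta})$ with
\[
|p_t(y,y)-p_t(x,x)|\geq c_0\,p_t(x,x).
\]
\end{theorem}

It may help to keep the real line in mind. There the diagonal is constant, and $y\mapsto p_{t/2}(y,\cdot)$ is a curve of constant speed on a sphere in $L^2$. A step that takes the diffusion time $s$ moves the curve by a fraction $\sqrt{s/t}$ of the radius, and $\sqrt{t/s}$ such steps are needed to cover the distance $\sqrt t$. We will see that the first of these facts holds whenever the diagonal is nearly constant. In an anomalous space far fewer steps are needed, and the two facts are then incompatible.

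\begin{proof}
Write $\ell=t^{1/\beta}$ and $F(y)=p_t(y,y)$, and define
\[
\varrho(y,z)^2=\|p_{t/2}(y,\cdot)-p_{t/2}(z,\cdot)\|_2^2=F(y)+F(z)-2p_t(y,z).
\]
Then $\varrho$ satisfies the triangle inequality. By \eqref{upper} and Lemma~\ref{basic}(2) there is $K_0\geq1$ such that $p_t(y,z)\leq F(y)/4$ whenever $d(y,z)\geq c_*K_0\ell$. Hence
\begin{equation}\label{separate}
\varrho(y,z)^2\geq F(y)/2\qquad\text{if } d(y,z)\geq c_*K_0\ell.
\end{equation}
Put $K=K_0+1$, choose $t_0<1$ with $K_0t_0^{1/\beta}\leq r_*$, and set
\[
\omega=\sup_{y\in B(x,K\ell)}\frac{|F(y)-F(x)|}{F(x)}.
\]
Note that $F(y)\simeq F(x)$ on $B(x,K\ell)$.

We first bound the mean square displacement in $\varrho$. For $0<s\leq t$ and $y\in B(x,K_0\ell)$ let
\[
I(y)=\int p_s(y,z)\varrho(y,z)^2\,d\mu(z).
\]
By conservation of mass and the semigroup property,
\begin{equation}\label{identity}
I(y)=\int p_s(y,z)\bigl(F(z)-F(y)\bigr)\,d\mu(z)+2\bigl(p_t(y,y)-p_{t+s}(y,y)\bigr).
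\end{equation}
The last term is $\lesssim(s/t)F(x)$, by convexity of $t\mapsto p_t(y,y)$ and Lemma~\ref{basic}(3). In the integral, the region $d(y,z)<\ell$ contributes at most $2\omega F(x)$. On the rest of $X$, \eqref{upper} and \eqref{doubling} give $F(z)\lesssim F(x)(d(y,z)/\ell)^m$ with $m=\max\{D,\beta\}$. By Lemma~\ref{basic}(1) this region contributes $\lesssim(s/t)^{m/\beta}F(x)\leq (s/t)F(x)$. Therefore
\begin{equation}\label{displacement}
I(y)\lesssim(\omega+s/t)F(x).
\end{equation}

Now let $\eta>0$ be small, and let $\delta$ and $x_0,\dotsc,x_n\in B(x,K_0\ell)$ be given by Assumption~\ref{chainassumption}. The steps of this chain have size at most $\rho=\delta K_0\ell$. Define $s$ by $\varepsilon_0s^{1/\beta}=2\rho$, so that $s/t=(2K_0/\varepsilon_0)^\beta\delta^\beta$. Since $\delta^\beta\leq\eta$, we have $s\leq t$ if $\eta$ is small enough. None of the implicit constants below depends on $\eta$ or $\delta$.

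Let $y,y'$ be consecutive points of the chain. For $z\in B(y,\rho)$, Lemma~\ref{basic}(2) and \eqref{doubling} show that both $p_s(y,z)$ and $p_s(y',z)$ are $\gtrsim V(y,\rho)^{-1}$. Average the inequality $\varrho(y,y')^2\leq2\varrho(y,z)^2+2\varrho(y',z)^2$ over these $z$ and apply \eqref{displacement}. The result is
\[
\varrho(y,y')^2\lesssim I(y)+I(y')\lesssim(\omega+\delta^\beta)F(x).
\]
Summing along the chain and using \eqref{separate},
\[
F(x)\lesssim\varrho(x_0,x_n)^2\lesssim n^2(\omega+\delta^\beta)F(x).
\]
Thus $1\leq C_1n^2(\omega+\delta^\beta)$ with $C_1$ independent of $\eta$. Fix $\eta\leq1/(2C_1)$, which also fixes $\delta$. Then $C_1n^2\delta^\beta\leq\frac12\leq C_1n^2\omega$, so $\omega\geq\delta^\beta$. The theorem follows with $c_0=\delta^\beta/2$.
\end{proof}

\section{Oscillation at every frequency}\label{frequency}

We now pass to the variable $u$ given by $t=e^{-\beta u}$, in which the diffusive length is $e^{-u}$.

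\begin{definition}
For $u\geq0$ and $t=e^{-\beta u}$, the \emph{ratio profile} of $x$ is
\[
f_x(u)=\log\frac{p_{t/2}(x,x)}{p_t(x,x)}.
\]
If $\mu$ is $\alpha$-regular we also have the \emph{normalized profile} $f_x(u)=t^{a}p_t(x,x)$. Both are extended by zero for $u<0$. Unless one is specified, $f_x$ may denote either.
\end{definition}

\begin{proposition}\label{holes}
Let $g_x=f_x$, or let $g_x=\psi*f_x$ for a fixed non-zero Schwartz function $\psi$. There are $\varepsilon,L>0$ and $\sigma\in(0,1)$, depending on $\psi$, such that for every $x\in X$ and $u\geq L$ there are $y\in B(x,Ke^{-u})$ and $v\in[-L,L]$ with
\[
|g_z(u+v)-g_x(u+v)|>2\varepsilon\qquad\text{for all } z\in B(y,\sigma e^{-u}).
\]
\end{proposition}

The point is that two nearby points have exponentially close profiles at large times, and a non-zero function that is exponentially small on a half-line cannot miss a band of frequencies. The next two lemmas make this precise.

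\begin{lemma}\label{profile}
The profiles have the following properties.
\begin{enumerate}
\item They are uniformly bounded, and uniformly Lipschitz on $[0,\infty)$.
\item $|f_x(u)-f_y(u)|\lesssim(e^ud(x,y))^\theta$ for all $u\in\mathbb{R}$ and $x,y\in X$.
\item There are $c_1,L_1>0$ such that for every $x$ and $u\geq L_1$ there are $y\in B(x,Ke^{-u})$ and $v\in[-L_1,L_1]$ with $|f_y(u+v)-f_x(u+v)|\geq c_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $u\geq0$ let $q_x(u)=\log p_{e^{-\beta u}}(x,x)$, and let $b=\beta^{-1}\log2$. The ratio profile is $q_x(u+b)-q_x(u)$. The normalized profile is $\exp(q_x(u)-\alpha u)$, which is $\simeq1$. Lemma~\ref{basic}(3) gives $0\leq q_x'\lesssim1$, and (1) follows.

Applying \eqref{holder} in each variable and using Lemma~\ref{basic}(2),
\begin{equation}\label{qholder}
|q_x(u)-q_y(u)|\lesssim(e^ud(x,y))^\theta\qquad\text{if } e^ud(x,y)\leq1.
\end{equation}
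This proves (2) when $e^{u+b}d(x,y)\leq1$. Otherwise (2) follows from boundedness.

For large $u$, Theorem~\ref{spacethm} gives $y\in B(x,Ke^{-u})$ with $|q_y(u)-q_x(u)|\geq c'$, where $c'=\log(1+c_0)$. This is (3) for the normalized profile, with $v=0$. By \eqref{qholder} there is a fixed integer $J$ such that $|q_y(u-Jb)-q_x(u-Jb)|\leq c'/2$ whenever $u\geq Jb$. For the ratio profile,
\[
q_x(u)-q_x(u-Jb)=\sum_{j=1}^Jf_x(u-jb),
\]
so (3) holds with $c_1=c'/(2J)$ and $v=-jb$ for some $j\leq J$.
\end{proof}

\begin{lemma}\label{uniqueness}
Let $f$ be bounded and continuous on $\mathbb{R}$, with $|f(v)|\leq Ce^{\theta v}$. If $\psi*f=0$ for a non-zero Schwartz function $\psi$, then $f=0$.
\end{lemma}
\begin{proof}
This is classical, but the proof is short. Since $\hat\psi\hat f=0$, the distribution $\hat f$ vanishes on an open interval. Let $\chi\neq0$ be a Schwartz function with $\hat\chi$ supported close to $0$. Then $\chi f\in L^1$, and its Fourier transform, a multiple of $\hat\chi*\hat f$, vanishes on a smaller interval. The function
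\[
w\mapsto\int e^{-wv}\chi(v)f(v)\,dv
\]
is analytic for $0<\re w<\theta$, is continuous up to $\re w=0$, and vanishes on a segment of that line. By Schwarz reflection it vanishes identically, so $\chi f=0$. The zeros of $\chi$ are isolated because $\chi$ is entire, and hence $f=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{holes}]
We claim that Lemma~\ref{profile}(3) holds with $g$ in place of $f$, for some constants $c_2$ and $L$. Only the case $g_x=\psi*f_x$ needs proof. If the claim fails, there are $x_n$ and $u_n\geq n$ such that
\[
|g_y(u_n+v)-g_{x_n}(u_n+v)|<1/n\qquad\text{for all } y\in B(x_n,Ke^{-u_n}),\ |v|\leq n.
\]
For large $n$ take $y_n$ as in Lemma~\ref{profile}(3), and put
\[
h_n(v)=f_{y_n}(u_n+v)-f_{x_n}(u_n+v).
\]
By Lemma~\ref{profile} and the Arzel\`a--Ascoli theorem, a subsequence of $h_n$ converges locally uniformly to a bounded continuous function $h$. This limit satisfies $|h(v)|\lesssim e^{\theta v}$ and $\max_{|v|\leq L_1}|h(v)|\geq c_1$. By dominated convergence $\psi*h=0$, which contradicts Lemma~\ref{uniqueness}. The claim is proved.

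If $d(y,z)<\sigma e^{-u}$ and $|v|\leq L$, then Lemma~\ref{profile} gives
\[
|g_y(u+v)-g_z(u+v)|\lesssim\int|\psi(w)|\min\bigl\{1,(\sigma e^{L-w})^\theta\bigr\}\,dw.
\]
When $g=f$ the bound is simply $(\sigma e^L)^\theta$. In both cases it tends to $0$ with $\sigma$. Choose $\sigma$ so that the left side is less than $c_2/2$, and put $\varepsilon=c_2/4$.
\end{proof}

\section{Oscillation of the heat kernel in time}\label{time}

We can now prove the main result.

\begin{theorem}\label{mainthm}
Suppose Assumptions~\ref{heatassumption} and~\ref{chainassumption} hold.
\begin{enumerate}
\item There is $h_0>0$ such that $\ent(f_x)\geq h_0$ for $\mu$-almost every $x$.
\item For $\mu$-almost every $x$, we have $\ent(\psi*f_x)>0$ for all non-zero $\psi\in L^1(\mathbb{R})$.
\item If $\mu$ is $\alpha$-regular, then the exceptional set in \textup{(1)} has Hausdorff dimension at most $\alpha-h_0$. For each non-zero $\psi\in L^1(\mathbb{R})$, the set where $\ent(\psi*f_x)=0$ has dimension less than $\alpha$.
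\end{enumerate}
\end{theorem}

The proof rests on the fact that few points can share a long stretch of their profiles. Write $E_\rho$ for the open $\rho$-neighborhood of a set $E$.

\begin{proposition}\label{porous}
Let $g_x$ and $\varepsilon$ be as in Proposition~\ref{holes}. There are $h,C>0$, depending on $\psi$, with the following property. Let $B$ be a ball of radius $1$, let $0\leq U_0\leq U$, and let $E\subset B$ be such that $|g_x-g_z|\leq2\varepsilon$ on $[U_0,U]$ for all $x,z\in E$. Then
\[
\mu(E_{e^{-U}})\leq Ce^{-2h(U-U_0)}\mu(2B).
\]
\end{proposition}
\begin{proof}
Increase $L$ so that $L\geq\log(2K)$ and $L\geq\log(2/\sigma)$. Let $u\in[U_0+L,U-L]$, and put $\rho=2Ke^{-u}$ and $\rho'=\sigma e^{-u}/2$. Choose a maximal set of points $x_i\in E$ at mutual distances at least $2\rho$. The balls $B(x_i,\rho)$ are disjoint, and the balls $B(x_i,3\rho)$ cover $E_\rho$.

By Proposition~\ref{holes} there is $y_i\in B(x_i,\rho/2)$ such that $B(y_i,2\rho')$ does not meet $E$. Thus $B(y_i,\rho')$ is contained in $B(x_i,\rho)$ and in $E_\rho\setminus E_{\rho'}$. By \eqref{doubling} its measure is at least $c\,V(x_i,3\rho)$, where $c\in(0,1)$ depends only on $\sigma$ and the standing constants. Summing over $i$,
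\[
\mu(E_{\rho'})\leq(1-c)\mu(E_\rho).
\]
Apply this first at $u=U_0+L$, and then repeatedly increase $u$ by $\log(4K/\sigma)$, which replaces $\rho$ by $\rho'$, for as long as $u\leq U-L$. The first radius is at most $1$ and the last is at least $e^{-U}$. The number of steps is at least $(U-U_0-2L)/\log(4K/\sigma)$, and the estimate follows. If $U-U_0<2L$ it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $g_x$, $\varepsilon$ and $h$ be as in Proposition~\ref{porous}. We show that the set $Z=\{x:\ent(g_x)<h\}$ is null, and that it has dimension at most $\alpha-h$ if $\mu$ is $\alpha$-regular.

For $x\in Z$ there is an integer $T\geq1$ with $N(g_x,\varepsilon/3,T)\leq e^{hT}$. Each member of the approximating family that is actually used may be replaced by a translate of $g_x$. Such a translate is continuous, so it may in turn be replaced by a polynomial with coefficients in $\mathbb{Q}[i]$, at a total error of at most $\varepsilon$. We obtain an integer $j_0\geq0$ and a set $\mathcal{P}$ of at most $e^{hT}$ such polynomials with the following property:
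\begin{equation}\label{blocks}
\text{for each } j\geq j_0 \text{ there is } P\in\mathcal{P}\text{ with } \sup_{v\in[0,T]}|g_x(jT+v)-P(v)|\leq\varepsilon.
\end{equation}
There are countably many triples $(T,j_0,\mathcal{P})$, and $X$ is a countable union of unit balls. It therefore suffices to fix a triple and a unit ball $B$, and to study the set $A$ of points of $B$ that satisfy \eqref{blocks}.

Let $U_0=j_0T$ and $U=U_0+mT$. Sort the points of $A$ according to the polynomials used on the first $m$ blocks. This divides $A$ into at most $e^{hmT}$ sets, to each of which Proposition~\ref{porous} applies. Hence
\[
\mu(A_{e^{-U}})\leq Ce^{-h(U-U_0)}\mu(2B).
\]
Letting $m\to\infty$ shows that $A$ is null. If $\mu$ is $\alpha$-regular, the same bound shows that an $e^{-U}$-separated subset of $A$ has $O(e^{(\alpha-h)U})$ points, so $A$ has dimension at most $\alpha-h$. The case $g_x=f_x$ gives (1) and the first part of (3).

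For each compact interval $I$ with distinct rational endpoints, fix a non-zero Schwartz function $\chi_I$ with $\hat\chi_I$ supported in $I$. Let $Z_I$ be the set where $\ent(\chi_I*f_x)=0$. We have just shown that $Z_I$ is null, and that it has dimension less than $\alpha$ in the regular case.

Now let $0\neq\psi\in L^1$, and choose $I$ on which $\hat\psi$ has no zeros. By Wiener's lemma \cite[Chapter~VIII]{Kat} there is $\psi'\in L^1$ with $\hat\psi'\hat\psi=1$ on $I$, so that $\chi_I=\chi_I*\psi'*\psi$. By Lemma~\ref{convolution}, $\ent(\psi*f_x)=0$ implies $x\in Z_I$. This proves the rest of (3), and shows that (2) holds off the null set $\bigcup_IZ_I$.
\end{proof}

\begin{corollary}\label{noasymptotics}
For $\mu$-almost every $x$ there is no formula
\[
p_t(x,x)=(1+o(1))\,t^{-b}\Lambda(t)\,e^{\Gamma(\log t)}\qquad\text{as } t\to0
\]
in which $b\in\mathbb{R}$, $\Lambda$ is slowly varying, and $\Gamma$ is periodic or almost periodic. Here $b$, $\Lambda$ and $\Gamma$ may depend on $x$.
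\end{corollary}
\begin{proof}
Such a formula makes the ratio profile asymptotic to a periodic or almost periodic function. In the periodic case that function is a pointwise limit of translates of the profile, so it is Lipschitz. In either case $\ent(f_x)=0$.
\end{proof}

In particular, in a geodesic space satisfying Assumption~\ref{heatassumption}, regular variation of $p_t(x,x)$ on a set of positive measure forces $\beta\leq2$. We also obtain a partial answer, for these spaces, to the question of whether one can hear one's location \cite{WX}.

\begin{corollary}
For any positive function $\gamma$, the set of $x$ for which $p_t(x,x)/\gamma(t)$ has a positive finite limit as $t\to0$ is null. If $\mu$ is $\alpha$-regular, this set has dimension less than $\alpha$. The same is therefore true of any set of points that have a common spectral measure $\nu_x$.
\end{corollary}
\begin{proof}
On this set the ratio profile is asymptotic to a single function. The set is therefore a countable union of sets $E$ to which Proposition~\ref{porous} applies with a fixed $U_0$ and every $U$. Let $U\to\infty$.
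\end{proof}

\section{Oscillation of other kernels}\label{other}

In this section $\mu$ is $\alpha$-regular and $f_x$ is the normalized profile. Call a Borel function $\varphi:[0,\infty)\to\mathbb{C}$ \emph{admissible} if it is not zero almost everywhere and $|\varphi(v)|\leq C(1+v)^{-a'}$ for some $a'>a$. Define
\[
f_x^\varphi(u)=t^a\int\varphi(t\lambda)\,d\nu_x(\lambda),\qquad t=e^{-\beta u},\quad u\geq0,
\]
and extend it by zero for $u<0$. This is the normalized diagonal of $\varphi(-t\Delta)$.

\begin{theorem}\label{multiplierthm}
For $\mu$-almost every $x$ and every admissible $\varphi$, the function $f_x^\varphi$ has positive entropy. It is not asymptotic to an almost periodic function, nor to a bounded measurable periodic function. For each fixed $\varphi$ the exceptional set has dimension less than $\alpha$.
\end{theorem}
\begin{proof}
For $\lambda\geq1$ we have $\nu_x([0,\lambda])\leq e\,p_{1/\lambda}(x,x)\lesssim\lambda^a$. Let $n_x$ be the image of the measure $\lambda^{-a}\,d\nu_x(\lambda)$ on $[1,\infty)$ under $\lambda\mapsto\beta^{-1}\log\lambda$. It gives uniformly bounded mass to unit intervals.

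The function $k_\varphi(u)=e^{-\alpha u}\varphi(e^{-\beta u})$ decays exponentially in both directions and is a non-zero element of $L^1$. The part of $\nu_x$ in $[0,1)$ contributes $O(t^a)$ to $f_x^\varphi$. Hence $f_x^\varphi$ and $k_\varphi*n_x$ are bounded, and their difference tends to $0$ at $+\infty$.

Write $k$ for $k_\varphi$ in the case $\varphi(v)=e^{-v}$, for which $f_x^\varphi=f_x$. By Fubini's theorem,
\[
k*f_x^\varphi=k*k_\varphi*n_x+o(1)=k_\varphi*f_x+o(1).
\]
By Theorem~\ref{mainthm}, $k*f_x^\varphi$ has positive entropy off exceptional sets of the stated size. Lemma~\ref{convolution} then gives $\ent(f_x^\varphi)>0$, which excludes almost periodic asymptotics. Finally, if $f_x^\varphi$ were asymptotic to a bounded measurable periodic function, then $k*f_x^\varphi$ would be asymptotic to a continuous periodic function and would have entropy zero.
\end{proof}

For the complex powers of the Laplacian, let
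\[
\zeta_x(s)=\int_{[1,\infty)}\lambda^{-s}\,d\nu_x(\lambda),\qquad\re s>a.
\]
When the spectrum is discrete, this differs by an entire function from the local zeta function $\sum_{\lambda_j>0}\lambda_j^{-s}\phi_j(x)^2$, which is the diagonal of $(-\Delta)^{-s}$.

\begin{theorem}\label{zetathm}
For $\mu$-almost every $x$, the line $\re s=d_s/2$ is a natural boundary for $\zeta_x$. No arc of this line admits a meromorphic continuation across it.
\end{theorem}
\begin{proof}
Let $\mathcal{L}(w)=\int_0^\infty e^{-wu}f_x(u)\,du$ for $\re w>0$. Up to a function analytic in $\re s>0$,
\[
\Gamma(s)\zeta_x(s)=\int_0^1t^{s-1}p_t(x,x)\,dt=\beta\,\mathcal{L}\bigl(\beta(s-a)\bigr),
\]
where $\Gamma$ is now the Gamma function. Suppose $\zeta_x$ continues meromorphically across an arc of $\re s=a$. Then $\mathcal{L}$ continues analytically to a neighborhood of some segment $iI$.

Let $\chi\neq0$ be a Schwartz function with $\hat\chi$ supported in $I$. Apply Fourier inversion to the convolution of $\chi$ with $e^{-\tau u}f_x(u)$, and let $\tau\downarrow0$. This gives
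\[
\chi*f_x(u)=\frac1{2\pi}\int_I\hat\chi(\xi)\mathcal{L}(i\xi)e^{i\xi u}\,d\xi.
\]
By the Riemann--Lebesgue lemma this tends to $0$ as $u\to\infty$. Hence $\ent(\chi*f_x)=0$, and $x$ lies in the exceptional set of Theorem~\ref{mainthm}(2).
\end{proof}

We end with some cases of these results.

\begin{example}[The local Weyl law]
Take $\varphi$ to be the indicator function of $[0,1]$. If the spectrum is discrete, then for almost every $x$ the function
\[
\lambda^{-d_s/2}\sum_{\lambda_j\leq\lambda}\phi_j(x)^2
\]
has no limit and is not asymptotically periodic in $\log\lambda$. On a pcfss set other than the interval this applies by Theorem~\ref{pcfthm}. It holds even in the non-lattice case, where the integral of this function over $x$ does converge \cite{KL}.
\end{example}

\begin{example}[The resolvent]
Suppose $d_s<2$, and take $\varphi(v)=(e^{i\vartheta}+v)^{-1}$ with $|\vartheta|<\pi$. Write $G^{(z)}$ for the kernel of $(z-\Delta)^{-1}$. For almost every $x$, and along every ray $z=|z|e^{i\vartheta}$, the function $|z|^{1-d_s/2}G^{(z)}(x,x)$ has positive entropy in the variable $\log|z|$. On a pcfss set $1-d_s/2=1/(S+1)$. Thus, except on the interval, the two-sided bound $G^{(\lambda)}(x,x)\simeq\lambda^{-1/(S+1)}$ of \cite{Rog} cannot be improved to an asymptotic formula with a constant, periodic or almost periodic coefficient on any set of positive measure.
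\end{example}

\begin{example}[Dirichlet conditions and blowups]
Let $X$ be a pcfss set other than the interval, let $p_t^D$ be the heat kernel with Dirichlet conditions on $V_0$, and let $x\notin V_0$. By the strong Markov property,
\[
0\leq p_t(x,x)-p_t^D(x,x)\leq\sup\{p_s(q,x):s\leq t,\ q\in V_0\},
\]
and the right side is bounded as $t\to0$ by \eqref{upper}. The Dirichlet and Neumann profiles therefore differ by $o(1)$. The proofs of Corollary~\ref{noasymptotics} and of Theorems~\ref{multiplierthm} and~\ref{zetathm} then apply to the Dirichlet Laplacian without change.

The two resolvents differ at $(x,x)$ by $O(\lambda^{-1})$ as $\lambda\to+\infty$. Each is the supremum of $f(x)^2/(\DF(f)+\lambda\|f\|_2^2)$ over the relevant form domain, so the resolvent of any blowup of $X$ lies between them at $(x,x)$. A blowup is a countable union of rescaled copies of $X$. Hence the conclusion of the previous example holds on the positive real axis at almost every point of every blowup.
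\end{example}

\begin{example}[Sierpinski carpets]
An unbounded generalized Sierpinski carpet, with its Hausdorff measure and the Euclidean metric, is $\alpha$-regular and satisfies Assumption~\ref{heatassumption} \cite{BB}. Its walk dimension exceeds $2$ \cite{Kaj3}. Every ball contains an edge of a cell of comparable size, and subdividing this edge verifies Assumption~\ref{chainassumption}. Thus Theorems~\ref{spacethm}, \ref{mainthm}, \ref{multiplierthm} and~\ref{zetathm} all apply, whether or not $d_s<2$.
\end{example}

\end{document}
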